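\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\les}{\lesssim}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\ot}{\otimes}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\bD}{\mathbf D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bra}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
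\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Large data for the Chern--Simons--Schr\"odinger equation]{Global solution and scattering for the Chern--Simons--Schr\"odinger equation with large data in $L^2(\R^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\bf 2020 Mathematics Subject Classification:} 35Q55, 35A01, 35B40, 35P25.}
\thanks{{\it Keywords and phrases.} Chern--Simons--Schr\"odinger equation, critical regularity, large data, scattering, gauge transformation.}

\begin{abstract}
We prove that the Chern--Simons--Schr\"odinger equation with pure gauge interaction is globally well-posed in the scale-critical space $L^2(\R^2)$, and that every solution scatters. The data are not assumed to be small, symmetric or localized. In an axial gauge the system becomes a one-dimensional derivative NLS with values in a Hilbert space. We control its high-low interactions for all times by a real, frequency-localized gauge transformation of the kind used by Kishimoto and Lee for the kinetic derivative NLS. An interaction Morawetz estimate and an almost conserved gauge-invariant energy close the argument.
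\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Chern--Simons--Schr\"odinger system for $\phi:\R_t\times\R^2_{x,y}\to\mathbb C$:
\begin{equation}\label{css}
\left\{\begin{aligned}
&i\bD_0\phi+\bD_1^2\phi+\bD_2^2\phi=-g\rho\phi,\qquad \phi(0)=\phi_0,\\
&\p_0A_1-\p_1A_0=-J_2,\quad \p_0A_2-\p_2A_0=J_1,\quad \p_1A_2-\p_2A_1=-\tfrac12\rho .
\end{aligned}\right.
\end{equation}
Here $(\p_0,\p_1,\p_2)=(\p_t,\p_x,\p_y)$, $\bD_j=\p_j+iA_j$, $\rho=\phi\ol\phi$, $J_j=\im(\ol\phi\bD_j\phi)$ and $g\in\R$. We impose the Coulomb gauge, so that
\[
(A_1,A_2)=\frac1{4\pi}\frac{(y,-x)}{x^2+y^2}*\rho,\qquad
A_0=\frac1{2\pi}\Big(\frac{x}{x^2+y^2}*J_2-\frac{y}{x^2+y^2}*J_1\Big).
\]
The model goes back to Jackiw and Pi \cite{JP}. We study the case $g=0$, in which the particles interact only through the gauge field. It is the mean-field equation for almost-bosonic anyons \cite{GL}.

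Smooth solutions conserve the mass $\|\phi\|_{L^2}^2$ and, when $g=0$, the energy $\|\bD_1\phi\|_{L^2}^2+\|\bD_2\phi\|_{L^2}^2$. The scaling $\phi\mapsto\lambda\phi(\lambda^2t,\lambda x,\lambda y)$ preserves the mass, so the critical space is $L^2(\R^2)$.

Let us review the known results. Berg\'e, de Bouard and Saut \cite{BBS} proved local well-posedness in $H^2$, and Huh \cite{Huh} obtained existence and uniqueness in $H^1$. Lim \cite{Lim} proved large-data local well-posedness in $H^s$, $s\ge1$, which becomes global when the energy controls the $H^1$ norm. Liu, Smith and Tataru \cite{LST} used the heat gauge to prove local well-posedness for small data in $H^s$, $s>0$. They left the $L^2$ problem open, even for small data, because of logarithmic divergences. Oh and Pusateri \cite{OP} showed that small, regular and localized solutions scatter. For large data in $L^2$, Liu and Smith \cite{LS} established global well-posedness and scattering for $g<1$ under the assumption of \emph{equivariance}. That symmetry removes the derivative from the nonlinearity. For the defocusing cubic NLS on $\R^2$, the large-data theorem without symmetry is due to Dodson \cite{Dod}.

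We prove the large-data theorem without symmetry for \eqref{css} with $g=0$.

\begin{thm}\label{thm:main}
Let $g=0$. The solution map $\phi_0\mapsto\phi$ of \eqref{css}, defined on Schwartz data, has a unique continuous extension
\[
L^2(\R^2)\to C(\R;L^2(\R^2))\cap L^\infty(\R;L^2(\R^2)).
\]
The extension is locally Lipschitz and defines a mass-preserving flow. For every $\phi_0\in L^2(\R^2)$ there exist $\phi_\pm\in L^2(\R^2)$ such that
\[
\lim_{t\to\pm\infty}\|\phi(t)-e^{it\Delta}\phi_\pm\|_{L^2}=0 .
\]
Moreover, the maps $\phi_0\mapsto\phi_\pm$ are homeomorphisms of $L^2(\R^2)$.
\end{thm}

\begin{rem}\label{rem:sol}
As in \cite{LST,Lim}, a rough solution is the unique limit of smooth ones. It also solves the gauge-equivalent equation \eqref{axial} in the sense of distributions; see Section \ref{sec:main}. We do not claim uniqueness among all distributional solutions.
\end{rem}

\begin{rem}
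Since the mass is arbitrary, the theorem covers every strength of the Chern--Simons coupling. In view of \cite{LS}, one expects the same result for all $g<1$. The case $g\ne0$ is not treated here.
\end{rem}

Our starting point is the work of Kishimoto and Lee \cite{KL} on the kinetic derivative NLS. There the non-local term $\mathcal H(\ol u\p_xu)u$ cannot be removed by a unimodular gauge. They multiply the positive and negative high frequencies by two different factors, of modulus $\exp(\mp\frac\beta2\p_x^{-1}|u|^2)$, and apply the energy method. They treat the terms containing $\p_x\ol u$ by time non-resonance, and they exploit the null structure of $\p_x(u\ol v)$.

In the axial gauge, \eqref{css} takes the form
\[
i\p_tu+\Delta u=\big(\cT\p_x(u\ot\ol u)\big)u+\tfrac1{16}\|u\|_{L^2_y}^4u,
\]
where $\cT$ is a bounded operator on kernels in the variable $y$. This is a one-dimensional non-local derivative NLS with the same null structure. We adapt the scheme of \cite{KL} to it, building the real gauge from the mass of the low frequencies. The gauge factors are bounded in terms of the total mass alone. We therefore obtain estimates for large data that do not depend on the length of the time interval. They show that the high frequencies of a rescaled solution stay extremely small, and this makes a truncated energy almost conserved for all times. Scattering then follows from global well-posedness by the pseudoconformal symmetry, as for the mass-critical NLS \cite{BC,Tao}.

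Several other ingredients have a history. The axial gauge and the quintic term appear in the dimensional reduction of Rougerie and Yang \cite{RY}. The bilinear estimate for free waves is due to Ozawa and Tsutsumi \cite{OT}. Hadama \cite{Had} built on it a small-data $L^2$ theory for scalar equations on the line, with potentials in $L^2_t\dot H^{-1/2}_x$. Lemma \ref{lem:second} is an operator-valued version of his key estimate, with a different proof. Our space $Z$ borrows from \cite{CK,KT,Gub}, and the use of an exponential weight to gain smoothing is as in Doi \cite{Doi}. The global argument is modeled on Dodson's long-time Strichartz estimates \cite{Dod}, the bilinear virial identities of Planchon and Vega \cite{PV}, and the $I$-method \cite{CKSTT}. See also \cite{Wang} for a recent modified-energy approach to the mass-critical NLS.

The plan is as follows. Section \ref{sec:gauge} derives the axial equation. Section \ref{sec:prelim} contains the linear theory and the bootstrap assumption. In Section \ref{sec:long} we bound the solution away from frequency zero, and in Section \ref{sec:high} we use the real gauge to prove rapid decay in frequency. Section \ref{sec:energy} gives the energy and Morawetz estimates. Theorem \ref{thm:main} is proved in Section \ref{sec:main}.

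\subsection*{Notations}
\noindent$\bullet$ From now on $g=0$, and all solutions have mass at most $M$. Implicit constants may depend on $M$, but never on the time interval. We set $\bra a=(1+a^2)^{1/2}$ and $\omega(x)=\bra x^{-2}$.

\noindent$\bullet$ We regard $f(t,x,y)$ as an $L^2_y$-valued function of $(t,x)$, and a kernel $F(t,x;y,y')$ as a function with values in the Hilbert--Schmidt operators on $L^2_y$. \emph{For such functions, $|\cdot|$ and $\bra{\cdot,\cdot}$ denote the norm and inner product of $L^2_y$ or $L^2_{y,y'}$.} We write $\|f\|_{L^p}$ for the $L^p_{t,x}$ norm of $|f|$, $\|f\|_2$ for the $L^2(\R^2)$ norm at a fixed time, and $\iint$ for integration in $(t,x)$.

\noindent$\bullet$ $f\ot\ol h$ is the kernel $f(y)\ol{h(y')}$. Thus $|f\ot\ol h|=|f||h|$ and $\bra{Fh,f}=\bra{F,f\ot\ol h}$. If $F$ is a sum of at most four such products, its trace norm is at most $2|F|$. Hence
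\begin{equation}\label{rank}
\|F(y,y)\|_{L^1_y}\le2|F| .
\end{equation}

\noindent$\bullet$ Convolutions, multipliers and spectra refer to $x$, unless a superscript $y$ is attached. We set $f^a=f(\cdot+a)$, $\de_af=f^a-f$, $D=|\p_x|$ and $\cD=\min(D,D^{1/2})$. Fix an even $\varrho\in C_0^\infty(-2,2)$ with $0\le\varrho\le1$ and $\varrho=1$ on $[-1,1]$. Then $P_{\xi_0,r}$ has symbol $\varrho((\xi-\xi_0)/r)$, $P_{\le R}=P_{0,R}$, $P_{>R}=1-P_{\le R}$, and $P_\pm$ projects onto $\pm\xi>0$.

\noindent$\bullet$ $L=i\p_t+\Delta$ and $U(t)=e^{it\Delta}$. A \emph{free wave} is a function $\psi=U(t)\psi(0)$ with $\psi(0)\in L^2$. On a given time interval, $\cI f$ and $\cI'f$ are the solutions of $Lz=f$ that vanish at the left and right endpoint, respectively. Thus $\iint\bra{\cI f,h}=\iint\bra{f,\cI'h}$.

\section{Gauge transformation}\label{sec:gauge}

We use the following result of Lim \cite[Theorem 1.1]{Lim}: for $s\ge1$, \eqref{css} is locally well-posed in $H^s$, and an $H^s$ solution continues as long as its $H^1$ norm stays bounded. The Hardy--Littlewood--Sobolev, Gagliardo--Nirenberg and diamagnetic inequalities give
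\[
\|A_j\phi\|_2\les\|\phi\|_2\|\phi\|_{L^4(\R^2)}^2\les\|\bD_1\phi\|_2+\|\bD_2\phi\|_2\qquad(j=1,2).
\]
By conservation of energy, Schwartz data therefore have global $H^\infty$ solutions. These remain Schwartz. Indeed, with $r=(1+x^2+y^2)^{1/2}$, the law $\p_t\rho=-2\operatorname{div}J$ and interpolation give
\[
\tfrac d{dt}\|r^k\phi\|_2\les\|r^{k-1}(\bD_1\phi,\bD_2\phi)\|_2\les_{k,\phi}\|r^k\phi\|_2+\|\phi\|_{H^k},
\]
as one justifies by truncating the weight. Until Section \ref{sec:main}, all solutions are Schwartz.

\begin{defn}[Axial gauge]
Let $\chi[u]=\frac1{4\pi}\arctan(y/x)*(u\ol u)$, with convolution on $\R^2$, and let $\Theta(u)=e^{i\chi[u]}u$. For a solution $\phi$ of \eqref{css} we set
\[
u=\Theta^{-1}(\phi)=e^{-i\chi[\phi]}\phi,\qquad n=|u|^2,\qquad \ga=u\ot\ol u,\qquad\Gamma_s=u^s\ot\ol u .
\]
We denote by $u^\perp$ the function obtained in the same way from the rotated solution $\phi(t,-y,x)$.
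\end{defn}

Since $\arctan$ is bounded, $\Theta^{\pm1}$ are Lipschitz on bounded subsets of $L^2$. They preserve the Schwartz class and commute with $L^2$ dilations.

\begin{lemma}
Let $(\cT F)(y,y')=-\frac i2\sgn(y-y')F(y,y')$. Then
\begin{equation}\label{axial}
Lu=\cN(u):=Vu+\tfrac1{16}n^2u,\qquad V=\cT\p_x\ga .
\end{equation}
\end{lemma}

\begin{proof}
Let $\p_y^{-1}$ be convolution in $y$ with $\frac12\sgn$. The gradient of $\arctan(y/x)$ is $(-y,x)/(x^2+y^2)$ plus the measure $(\pi\sgn(y)\de_{x=0},0)$. Using also $\p_t\rho=-2\operatorname{div}J$, we find that the potentials $a_j=A_j+\p_j\chi$ of $u$ are
\[
a_1=\tfrac12\p_y^{-1}\rho,\qquad a_2=0,\qquad a_0=-\p_y^{-1}J_1=-\p_y^{-1}\big(\im(\ol uu_x)+a_1\rho\big).
\]
Hence
\begin{align*}
Lu&=(a_0-i\p_xa_1+a_1^2)u-2ia_1u_x\\
&=-iu\,\p_y^{-1}(u\ol u_x)-iu_x\p_y^{-1}\rho+\big(a_1^2-\p_y^{-1}(a_1\rho)\big)u .
\end{align*}
The first two terms form $Vu$. Since $a_1\rho=\p_y(a_1^2)$ and $a_1\to\pm n/4$ as $y\to\pm\infty$, the last bracket equals $n^2/16$.
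\end{proof}

The operator $\cT$ has norm $\frac12$ and commutes with taking adjoints, so $V$ is self-adjoint. Equation \eqref{axial} is invariant under scaling, Galilean boosts in $x$, and the reflection $u\mapsto\ol u(-t,-x,y)$. We write $\cC(f_1,f_2,f_3)=(\cT\p_x(f_1\ot\ol{f_2}))f_3$.

To pass information between $u$ and $u^\perp$ we use the gauge-invariant quantities
\[
W^j_s=\phi(\cdot+se_j)\,\ol\phi\,\exp\Big(i\int_0^sA_j(\cdot+s'e_j)\,ds'\Big),\qquad E^j_s=2\int_{\R^2}(\rho-\re W^j_s).
\]
With $\theta_s=\int_x^{x+s}a_1\,dx'$ we have $W^1_s=e^{i\theta_s}u^s\ol u$ and $W^2_s=\ga(x;y+s,y)$. Every estimate for $W^1$ obtained from $u$ has a counterpart for $W^2$ obtained from $u^\perp$, with $x$ and $y$ exchanged.

\begin{lemma}
We have
\begin{equation}\label{equiv}
E^1_s\sim\|\de_su\|_2^2,\qquad E^2_s=\|\de^y_su\|_2^2\sim\|\de_su^\perp\|_2^2 .
\end{equation}
Let $h>0$ and $\tau_hf(y)=f(y+h)$. For a Schwartz kernel $F$ put $F_s(x,y)=F(x;y+s,y)$. Then
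\begin{equation}\label{wilson}
i\tr\big((\cT\p_xF)[\tau_h,F]\big)=\frac12\int_0^h\!\!\int\p_xF_s(y)\,(\de_h^yF_{h-s})(y+s-h)\,dy\,ds+\p_xr,\quad|r|\les|F|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $E^1_s=\|e^{i\theta_s}u^s-u\|_2^2$ and $\sup|\theta_s|\le\|\de_sn\|_{L^1_x}\les\min(\|\de_su\|_2,(E_s^1)^{1/2})$. This gives \eqref{equiv}. The left side of \eqref{wilson} is
\[
\frac12\int\!\!\int\sgn(y-y')\,\p_xF(y,y')\big(F(y'+h,y)-F(y',y-h)\big)\,dy\,dy' .
\]
In the first term, move $\p_x$ to the other factor and rename $(y'+h,y)$ as $(y,y')$. Since $\sgn(y-y')+\sgn(y'-y+h)=2\cdot1_{y-h<y'<y}$, we obtain
\[
-\int_0^h\!\!\int\p_xF_s(y)F_{h-s}(y+s-h)\,dy\,ds
\]
modulo a term $\p_xr$. Moving $\p_x$ again and exchanging $s$ with $h-s$ turns this into $\int_0^h\int\p_xF_s(y)F_{h-s}(y+s)\,dy\,ds$. We average the two expressions.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

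\subsection{Function spaces}
For an interval $J$ let
\[
B_J(z,z')=\|D^{1/2}(z\ot\ol{z'})\|_{L^2(J\times\R)},\qquad\|G\|_{\cV(J)}=\|D^{-1/2}G\|_{L^2(J\times\R)} .
\]
Thus $B_J(z,z')$ is the supremum of $|\iint\bra{Gz',z}|$ over the unit ball of $\cV(J)$. In duality arguments we take $G$ in a dense class of regular kernels.

\begin{lemma}\label{lem:second}
Let $\wt G(t)=U(-t)G(t)U(t)$ and $[G]=\int\wt G\,dt$. In the Hilbert--Schmidt norm on $L^2(\R^2)$,
\[
\|[G]\|_{HS}=2^{-1/2}\|G\|_{\cV},\qquad
\Big\|\int_{t_2<t_1}\wt G_1(t_1)\wt G_2(t_2)\,dt_1dt_2\Big\|_{HS}\les\|G_1\|_\cV\|G_2\|_\cV .
\]
\end{lemma}

\begin{proof}
Put $\mathsf g(t,b)=e^{-it\p_y^2}\widehat G(t,b)e^{it\p_y^2}$. After the Fourier transform in $x$, the kernel of $[G]$ is
\[
(2\pi)^{-1/2}\int e^{it(\xi^2-\xi'^2)}\mathsf g(t,\xi-\xi')\,dt .
\]
Plancherel's theorem in $t$ shows that $G\mapsto\sqrt2[G]$ is unitary onto the Hilbert--Schmidt class.

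It therefore suffices to bound the trace of the double integral times $[G_3]$, where $\|G_j\|_\cV\le1$. We may assume that each $\mathsf g_j$ is smooth and compactly supported in $b>0$ or in $b<0$. Write the trace as an integral over three frequencies, with differences $b_1,b_2,b_3$. A common shift $\xi$ of the three frequencies changes the phase by $2\xi\sum b_jt_j$. By Fourier inversion, the trace equals
\begin{equation}\label{sigma}
\int_\Sigma1_{t_2<t_1}\tr\big(\mathsf g_1(t_1,b_1)\mathsf g_2(t_2,b_2)\mathsf g_3(t_3,b_3)\big)\,d\varsigma,\qquad
\Sigma=\Big\{\sum b_j=\sum b_jt_j=0\Big\},
\end{equation}
where $d\varsigma$ is $|b_3|^{-1}db_1db_2dt_1dt_2$ times a fixed function of constant modulus. If $1_{t_2<t_1}$ is replaced by $\prod\chi_j(t_j)$, the same integral equals $\tr([\chi_1G_1][\chi_2G_2][\chi_3G_3])$. It is then bounded by $\prod\|\chi_jG_j\|_\cV$. By dominated convergence, this bound also holds for indicator functions of intervals.

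On $\Sigma$ we have
\[
b_1b_2(t_1-t_2)=b_2b_3(t_2-t_3)=b_3b_1(t_3-t_1).
\]
Two of the $b_j$, say $b_k$ and $b_l$, have the same sign. After exchanging $k$ and $l$ if necessary, the condition $t_2<t_1$ is equivalent to $t_k<t_l$. Moreover, the third time is a convex combination of $t_k$ and $t_l$.

Bisect an interval containing the time supports repeatedly, so that $\|G_j\|_{\cV(J)}^2\les2^{-m}$ for the $2^m$ intervals $J$ of generation $m$ and the lengths tend to zero. The set $\{t_k<t_l\}$ is the disjoint union of the products $J^-\times J^+$ of the two halves of these intervals. On such a product the third time lies in $J$. Hence \eqref{sigma} is $O(\sum_m2^m2^{-3m/2})=O(1)$.
\end{proof}

\begin{defn}
Let $\|z\|_{\cB(J)}=\|z\|_{L^\infty_JL^2}+\sup_\psi B_J(z,\psi)$, where $\psi$ ranges over free waves of unit mass. Let $z_J$ be the free wave that equals $z$ at the left endpoint of $J$. For a compact interval $I$, the norm $\|z\|_{Z(I)}$ is the infimum of $\|z\|_{L^\infty_IL^2}+(\int_I\nu)^{1/2}$ over all $0\le\nu\in L^1(I)$ such that
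\[
\|z-z_J\|_{\cB(J)}^2\le\int_J\nu\qquad\text{for all intervals }J\subset I .
\]
\end{defn}

This norm is invariant under translations, scaling and boosts in $x$. In particular, convolution with a finite measure is bounded on $Z$. By Lemma \ref{lem:second} and duality, $\|\psi\|_\cB\les\|\psi(0)\|_2$ and $\|\cI(G\psi)\|_\cB\les\|G\|_\cV\|\psi(0)\|_2$ for free waves, on every interval. The first bound gives $\|z\|_{Z(I\cup I')}\les\|z\|_{Z(I)}+\|z\|_{Z(I')}$ for adjacent intervals. The second gives
\begin{equation}\label{GZ}
\|\cI(G\psi)\|_Z+\|\cI'(G\psi)\|_Z\les\|G\|_\cV\|\psi(0)\|_2 .
\end{equation}

\begin{lemma}\label{lem:Z}
{\rm(i)} $B(z,z')\les\|z\|_Z\|z'\|_Z$ and $\|z\|_{L^6}\les\|z\|_Z$.

{\rm(ii)} Suppose that
\begin{equation}\label{dual}
\Big|\iint_{J\times\R}\bra{f,\zeta}\Big|\le\Big(\int_J\nu\Big)^{1/2}\|\zeta\|_{Z(J)}\qquad\text{for all }J\subset I\text{ and all }\zeta .
\end{equation}
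Then $\|\cI f\|_{Z(I)}\les(\int_I\nu)^{1/2}$. In particular,
\[
\|\cI(Gz)\|_Z\les\|G\|_\cV\|z\|_Z,\qquad\|\cI f\|_Z\les\|f\|_{L^{6/5}+L^1_tL^2}.
\]
\end{lemma}

\begin{proof}
(i) Normalize $z$ and $z'$, and bisect $I$ with respect to the density $\nu+\nu'+|I|^{-1}$. Let $z_m=z_J$ on each interval $J$ of generation $m$, and define $z_m'$ likewise. Then
\begin{align*}
z\ot\ol{z'}={}&z_0\ot\ol{z'}+(z-z_0)\ot\ol{z_0'}\\
&+\sum_{m\ge1}\Big((z_m-z_{m-1})\ot\ol{(z'-z'_{m-1})}+(z-z_m)\ot\ol{(z_m'-z'_{m-1})}\Big).
\end{align*}
On an interval of generation $m$, each product in the $m$-th term has one factor that is a free wave of norm $O(2^{-m/2})$. The other factor is $O(2^{-m/2})$ in $\cB$. Square summation over the $2^m$ intervals gives $O(2^{-m/2})$, which is summable. The one-dimensional Strichartz estimate similarly gives $\|z_m-z_{m-1}\|_{L^6}\les2^{m/6-m/2}$.

(ii) By duality, the $\cB(J)$ norm of $\cI f-(\cI f)_J$ is computed by testing $f$ against free waves and against $\cI'(G\psi)$. We apply \eqref{GZ}. The special cases follow from (i).
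\end{proof}

\subsection{Slow and fast functions}
Let $C_0$ be the absolute constant in \eqref{transport} below. Put $C_1=2C_0+20$ and $Q=P_{>C_1}$. A function is \emph{fast} if its spectrum lies in $|\xi|\ge C_1$. For a $C_0$-Lipschitz curve $X(t)$, let $1_X$ be the indicator function of the tube $|x-X(t)|\le1$. We define
\[
\|z\|_K=\sup_X\|1_X\bra D^{1/2}z\|_{L^2},\qquad\|z\|_Y=\|z\|_Z+\|z\|_K,
\]
\[
\|v\|_S=\sup\Big\{\|Fv\|_{L^2}:\ F=F(t,x)\text{ scalar},\ \sup_X\|1_XF\|_{L^2}\le1\Big\}.
\]
These norms are translation invariant. In particular $\|v_x\|_S\les\|v\|_S$ when $v$ has spectrum in $[-2,2]$.

Let $z$ have spectrum in $|\xi|\ge\mu\ge1$. Then $\sup_X\|1_Xz\|_{L^2}\les\mu^{-1/2}\|z\|_K$. We use the formula $D^{1/2}f=c\int(f-f^a)|a|^{-3/2}da$, and estimate differences by derivatives when $|a|\le1$. If $\|\beta\|_S+\|\beta_x\|_S\les1$, this gives
\begin{equation}\label{slowfast}
\begin{gathered}
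\|z\ot\ol\beta\|_{L^2}+\|D^{1/2}(z\ot\ol\beta)-D^{1/2}z\ot\ol\beta\|_{L^2}\les\mu^{-1/2}\|z\|_K,\\
B(z,\beta)\les\|z\|_K .
\end{gathered}
\end{equation}
If in addition $z=P_\pm z$, and $q\ge0$ satisfies $|q_x|\les q$ and $\|q^{1/2}\|_S\les1$, the same formula applied to $[D^{1/2},q]$ gives
\begin{equation}\label{garding}
\iint q\im\bra{z_x,z}=\pm\iint q|D^{1/2}z|^2+O(\mu^{-1/2}\|z\|_K^2).
\end{equation}
We also record a consequence of the Gagliardo formula for the $\dot H^{1/2}$ norm. If $\Phi$ is scalar, $|\Phi|\les1$, and $\mathsf M$ is the maximal function, then $\int|\de_a\Phi|^2a^{-2}da\les\mathsf M\Phi_x$. Hence
\begin{equation}\label{product}
\int|D^{1/2}(\Phi F)|^2dx\les\int\big(|D^{1/2}F|^2+(\mathsf M\Phi_x)|F|^2\big)dx .
\end{equation}

\begin{lemma}\label{lem:Y}
{\rm(i)} Fast free waves satisfy $\|\psi\|_K\les\|\psi(0)\|_2$.

{\rm(ii)} Suppose that \eqref{dual} holds for all fast $\zeta$, with $\|\zeta\|_{Y(J)}$ in place of $\|\zeta\|_{Z(J)}$. Then $\|Q\cI f\|_{Y(I)}\les(\int_I\nu)^{1/2}$.
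\end{lemma}

\begin{proof}
We first note that
\begin{equation}\label{KB}
\|z\|_{K(J)}\les\|z\|_{\cB(J)}\qquad\text{if }|J|\le1 .
\end{equation}
To see this, take a Gaussian free wave $\psi$ with $|\psi|\gtrsim1$ on the tube, and use that $[D^{1/2},\psi]$ is bounded on $L^2$.

Fix $X$, and let $F\in L^2$ have bounded support in time. Put
\[
h=Q\bra D^{1/2}(1_XF),\qquad J_k=[k,k+1],\qquad h_k=1_{J_k}h,\qquad\alpha_k=\|1_{J_k}F\|_{L^2}.
\]
We let $\cI$ start at $t=-\infty$ and claim that
\begin{equation}\label{tube}
\|\cI h\|_{\cB(\R)}+\|\cI h\|_{K(\R)}\les\|F\|_{L^2}.
\end{equation}
By \eqref{KB} and Lemma \ref{lem:Z}, $\|\cI h_k\|_\cB\les\alpha_k$. For $t\ge k+1$, the function $\cI h_k$ coincides with a fast free wave $\psi_k$.

Consider the kernel of $P_\pm Q\bra D^{1/2}e^{i(t-s)\p_x^2}$ at $(x,x')$, where
\[
|t-s|\ge1,\qquad|x'-X(s)|\le1,\qquad\pm\sgn(t-s)(x-X(t))\le1 .
\]
The $\xi$-derivative of the phase has size $\gtrsim|t-s||\xi|+|x-X(t)|$. So this kernel and its $x$-derivatives are $O((|t-s|+|x-X(t)|)^{-10})$. The same holds for any similar symbol supported in $|\xi|\ge C_1/2$. It follows that the inner product of $\psi_k$ and $\psi_l$ is $O(\bra{k-l}^{-2}\alpha_k\alpha_l)$, and so $\|\sum\psi_k\|_2\les\|F\|_{L^2}$. The dual of this bound, with $P_{>C_1/2}$ in place of $Q$, is (i).

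Let $p_+$ be a smooth function of $x-X(t)$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Let $p_-=1-p_+$. For fast free waves we have
\begin{equation}\label{cut}
\|p_\pm\psi\|_{\cB}+\|p_\pm\psi\|_K\les\|\psi(0)\|_2 .
\end{equation}
The $K$ bound follows from (i), because the kernel of $[\bra D^{1/2},p_\pm]$ is dominated by an integrable function of $x-x'$. For the $\cB$ bound, apply \eqref{product} to $F'=\psi\ot\ol{\psi'}$, where $\psi'$ has unit mass. We must bound $\iint\bra{x-X}^{-1}|F'|^2$. On a dyadic shell $\Omega_r=\{r\le\bra{x-X(t)}<2r\}$, subtracting the mean of $F'$ gives
\[
\frac1r\int_{\Omega_r}|F'|^2\les\int_{\Omega_r\times\Omega_r}\frac{|F'(x)-F'(x')|^2}{|x-x'|^2}+\frac1{r^2}\int_{\Omega_r}|\psi|^2 .
\]
Integrating in $t$ and summing in $r$ gives $B(\psi,\psi')^2+\sum_rr^{-1}\|\psi\|_K^2$. This proves \eqref{cut}.

Now set $r_k=\cI h_k-\sum_\pm p_\pm P_\pm\psi_k$. Then $\|r_k\|_{\cB(J_l)}\les\bra{k-l}^{-2}\alpha_k$. For $|k-l|\le1$ this follows from \eqref{cut}. On the other intervals, $r_k=\sum_\pm p_\mp P_\pm\psi_k$ if $l>k$, and $r_k=-\sum_\pm p_\pm P_\pm\psi_k$ if $l<k$. There the kernel bound controls $r_k$ and $Lr_k$ in $L^\infty_tL^2$, and Lemma \ref{lem:Z} applies. Young's inequality and \eqref{KB} now bound $\sum r_k$, while \eqref{cut} bounds $p_\pm P_\pm\sum\psi_k$. This proves \eqref{tube}.

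Applying \eqref{tube} to $1_JF$ and using (i), we get $\|\cI h\|_Y+\|\cI'h\|_Y\les\|F\|_{L^2}$ on every interval. By duality, Lemma \ref{lem:Z}(i) and \eqref{GZ}, it follows that $\|Q\cI'(G\psi)\|_Y\les\|G\|_\cV\|\psi(0)\|_2$. Finally, the $Y$ norm of $Q\cI f$ is computed by testing $f$ against $Q\psi$, $Q\cI'(G\psi)$ and $\cI'h$. This proves (ii).
\end{proof}

\subsection{Fundamental estimates and bootstrap assumption}
For a solution $u$ of \eqref{axial} we put
\[
\cG(J)^2=\|\cD\ga\|_{L^2(J\times\R)}^2+\int_\R\omega(s)\|\cD\Gamma_s\|^2_{L^2(J\times\R)}\,ds .
\]
This quantity is additive in $J$. Our bootstrap assumption on $I=[0,T]$ is that \emph{both $u$ and $u^\perp$} satisfy
\begin{equation}\label{boot}
\sup_{|a|\le1}\|\de_au\|_{L^\infty_IL^2}\le\ve,\qquad\cG(I)\le\ve,\qquad\|P_{>1/32}u\|_{Z(I)}\le\ve^{1/2}.
\end{equation}
Here $\ve=\ve(M)$ is small, and implicit constants do not depend on it. In the rest of this section we assume only that $\cG\le1$.

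Let $P_1,P_2$ be multipliers whose kernels are sums of a point mass at zero and a function that is $O(\bra a^{-4})$. By Minkowski's and the Cauchy--Schwarz inequalities,
\begin{equation}\label{G1}
\|\cD(P_1u\ot\ol{P_2u})\|_{L^2}\les\cG,\qquad\|\cD(P_1u\ot\ol{u^a})\|_{L^2}\les\bra a\cG,
\end{equation}
where the second bound requires that $P_1$ have no point mass. If the symbols have separated supports, we also get $\||P_1u||P_2u|\|_{L^2}\les\cG$. For cutoffs that are smooth, or separated, only at a scale $d\le1$, these bounds hold with a loss $d^{-C}$.

By \eqref{rank}, $|\de_an|\les|\de_a\ga|$, and hence $\|\cD n\|_{L^2}\les\cG$. The Gagliardo--Nirenberg inequalities
\begin{equation}\label{GN}
\|f\|_{L^4}^2\les\|f\|_{L^\infty_tL^1_x}\|f_x\|_{L^2},\qquad\|f\|_{L^3}^3\les\|f\|_{L^\infty_tL^1_x}\|D^{1/2}f\|_{L^2}^2
\end{equation}
then give
\begin{equation}\label{G2}
\|P_{\le1}u\|_{L^8}^4+\|\omega*n\|_{L^4}^2+\|P_{>1}n\|_{L^3}^{3/2}\les\cG .
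\end{equation}

The next lemma describes the error made by truncating the equation. For $R\ge1$ we define $e_R$ by
\begin{equation}\label{trunc}
LP_{\le R}u=H_RP_{\le R}u+e_R,\qquad H_R=P_{\le R}V+\tfrac1{16}(P_{\le R}n)^2 .
\end{equation}
Note that $H_R$ is self-adjoint. We set $\kappa_R=\|\min(D/R,1)\bra D^{1/2}\ga\|_{L^2}$, so that $\kappa_R\les\cG$.

\begin{lemma}\label{lem:error}
Suppose that $\|f\|_{L^8\cap L^\infty}\les1$ and $\|\cD(f\ot\ol{u^a})\|_{L^2}\les\bra a$ for all $a$. Then $\bra{e_R,f}=\p_xj+\sigma$, where
\[
|j|\le\mathsf b\,(\omega*|f|^2)^{1/2}(\omega*n)^{1/2},\quad\|\mathsf b\|_{L^2}\les\kappa_R,\quad\Big|\iint\Phi\sigma\Big|\les\kappa_R\|\Phi\|_{L^\infty_tW^{1,\infty}_x}.
\]
\end{lemma}

\begin{proof}
Let $k$ be the kernel of $P_{\le R}$, and put $G_a=\cT(\ga^a-P_{\le R}\ga)$. Then
\[
e_R=\int k(a)\Big(\p_xG_a+\tfrac1{16}\big((n^a)^2-(P_{\le R}n)^2\big)\Big)u^a\,da,
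\]
and $\|\bra D^{1/2}G_a\|_{L^2}+\|n^a-P_{\le R}n\|_{L^2}\les\bra{Ra}\kappa_R$. By \eqref{G2}, $n$ is bounded in $L^4+L^3$. Hence $(n^a+|P_{\le R}n|)|u^a||f|$ is bounded in $L^2$, and the quintic part of $\bra{e_R,f}$ is $O(\kappa_R)$ in $L^1$. With $F=f\ot\ol{u^a}$, the cubic part is the average of
\[
\bra{\p_xG_a,F}=\p_x\bra{G_a,P_{\le1}F}-\bra{G_a,\p_xP_{\le1}F}+\bra{\p_xG_a,P_{>1}F}.
\]
The first term gives $\p_xj$, and the second is in $L^1$. For the third we use that $W^{1,\infty}$ functions are multipliers on $H^{1/2}$.
\end{proof}

\begin{lemma}\label{lem:slow}
Let $v=P_{\le1}u$ and $\varpi=\omega*|v|^2$. Then
\begin{equation}\label{transport}
\p_t\varpi+\p_x(c\varpi)=\sigma_0,\qquad|c|\le C_0,\qquad\|\sigma_0\|_{L^1}\les\cG,
\end{equation}
where $C_0$ is an absolute constant. Moreover, $\|v\|_S+\|\varpi^{1/2}\|_S\les1$.
\end{lemma}

\begin{proof}
With absolute constants, $|v|^2+|v_x|^2\les\varpi$ and $\omega*\omega+|\omega'|\les\omega$. We have
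\[
\p_t|v|^2+2\p_x\im\bra{v_x,v}=2\im\bra{e_1,v}.
\]
Lemma \ref{lem:error} applies with $f=v$, by \eqref{G1} and \eqref{G2}. It gives $|j|\le\varpi+C\mathsf b^2$. Split $j$ accordingly and convolve with $\omega$. The part bounded by $\varpi$ goes into $c\varpi$, and the other part goes into $\sigma_0$. This proves \eqref{transport}, with $|c_x|\les1$.

By Duhamel's formula along the flow of $c$, the density $\varpi$ is dominated by a superposition of point masses moving on $C_0$-Lipschitz curves. Their total mass is $O(1)$. Since $\varpi\les\varpi*1_{[-1,1]}$, the last claim follows.
\end{proof}

\section{Long-time bilinear estimates}\label{sec:long}

In this section we improve the third bound in \eqref{boot}.

\begin{prop}\label{prop:long}
Under \eqref{boot}, we have $\|P_{>1/32}u\|_{Z(I)}+\|Qu\|_{Y(I)}\les\ve$.
\end{prop}

\subsection{Setup}
The difficulty is that waves with nearby frequencies travel together. We argue by induction on the frequency separation, using the following lemma.

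\begin{lemma}\label{lem:step}
There is an absolute constant $A$ with the following property. Let $d\le1$, and let $P$ be convolution with a measure of norm $O(1)$. Let $u=z+\sum_jv_j$, with $O(1/d)$ pieces $v_j=P_ju$. Assume that the symbol of $P_j$ is a bump function adapted to $[\xi_j-d,\xi_j+d]$, where $|\xi_j|\le1$, and that $\xi_j$ is at distance at least $2C_1d$ from the support of the symbol of $P$. If $\cG(J)\le d^A$ and $\|z\|_{Z(J)}\le1$, then
\begin{equation}\label{step}
\|Pu\|_{Z(J)}\les\|Pu\|_{L^\infty_JL^2}+\|z\|_{Z(J)}^3+d^{-A}\cG(J).
\end{equation}
If $z=P_{>1/32}u$, the same bound holds for $\|Qu\|_{Y(J)}$, with $P=Q$ and $d=1$.
\end{lemma}

\begin{proof}
Fix $j$. Boost and rescale so that $\xi_j=0$ and $d=1$. This multiplies $\cG$ by $O(1/d)$, and in the new frame $P=PQ$. By Lemma \ref{lem:slow}, the images of $v_j$ and $\p_xv_j$ are bounded in $S$. We apply \eqref{slowfast} and Lemma \ref{lem:Y} and return to the original frame. This gives
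\begin{equation}\label{piece}
\begin{gathered}
\|P\cI(Gv_j)\|_Z\les\|G\|_\cV,\\
\|P\cI f\|_Z\les d^{-C}\|F\|_{L^2}\quad\text{if }|f|\le|F|(|v_j|+|\p_xv_j|).
\end{gathered}
\end{equation}
We now expand
\[
Vu=\cC(z,z,z)+\sum_j\big(Vv_j+\cC(v_j,u,z)+\cC(z,v_j,z)\big).
\]
The first term contributes $\|z\|_Z^3$. For $Vv_j$ we use \eqref{piece} and $\|P_{\le1}V\|_{L^2}+\|P_{>1}V\|_\cV\les\cG$.

In $\cC(v_j,u,z)$, split $u=\wt v+(u-\wt v)$ with $\wt v=P_{\xi_j,2d}u$. The spectra of $v_j$ and $u-\wt v$ are $d$-separated. By \eqref{G1}, the corresponding potential is $O(d^{-C}\cG)$ in $\cV$, and Lemma \ref{lem:Z} applies. In $P\cC(v_j,\wt v,z)$ we may replace $z$ by $z'=(1-P_{\xi_j,5d})z$, because the remaining part has spectrum within $15d$ of $\xi_j$. The spectra of $\wt v$ and $z'$ are $d$-separated. Thus $F=(|\wt v|+|\wt v_x|)|z'|$ is $O(d^{-C}\cG)$ in $L^2$, and \eqref{piece} applies. The term $\cC(z,v_j,z)$ is treated in the same way.

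Finally, $|n^2u|\les|z|^5+d^{-C}\sum|v_j|^5$, and we split $n^2u$ accordingly. The first part is estimated in $L^{6/5}$. For the others we use \eqref{piece} with $F=|v_j|^4$, which is $O(d^{-C}\cG)$ in $L^2$ by \eqref{G1} and \eqref{GN}.

For the last assertion, take the single piece $P_{\le1/32}u$. No change of frame is needed, and Lemma \ref{lem:Y} bounds every term in $Y$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:long}}
The last part of Lemma \ref{lem:step} gives $\|Qu\|_Y\les\ve+\ve^{3/2}$. For the remaining frequencies, let $r_k=10^{-k-3}$ and
\[
\alpha_k=\sup\big\{\|P_{\xi,r_k}u\|_{Z(J)}:\ |\xi|\ge\tfrac1{64}+10r_k,\ J\subset I,\ \cG(J)\le10^{-kA}\ve\big\}.
\]
Since $u$ is Schwartz and $I$ is compact, $\alpha_k\to0$ as $k\to\infty$.

Take $\xi$ and $J$ as in the definition of $\alpha_k$. We apply Lemma \ref{lem:step} with
\[
P=P_{\xi,r_k},\qquad d=r_k/(2C_1),\qquad z=P_{>1/32}u+P_{\le1/32}P_{\xi,4r_k}u .
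\]
The support of the symbol of $P_{\xi,4r_k}$ is covered by $O(1)$ intervals of radius $r_{k+1}$ whose centers are admissible for $\alpha_{k+1}$. Also, $J$ is a union of $O(1)$ intervals admissible for $\alpha_{k+1}$. Hence $\|z\|_{Z(J)}\les\ve^{1/2}+\alpha_{k+1}$. The first bound in \eqref{boot} gives $\|Pu\|_{L^\infty L^2}\les\ve$. Therefore
\[
\alpha_k\le C\ve+C(\ve^{1/2}+\alpha_{k+1})^3\qquad\text{whenever }\alpha_{k+1}\le\ve^{1/2}.
\]
For small $\ve$, downward induction gives $\alpha_k\le2C\ve$ for every $k$. We finish by covering the spectrum of $(P_{>1/32}-Q)u$ with $O(1)$ intervals of radius $r_0$. \qed

\subsection{Consequences for $W^j_s$}
Proposition \ref{prop:long}, Lemma \ref{lem:slow} and \eqref{slowfast} give
\begin{equation}\label{fastu}
B(\zeta,u^a)\les\|\zeta\|_Y\qquad\text{for fast }\zeta\text{ and all }a .
\end{equation}
Together with \eqref{G1}, this shows that $\|\cD\Gamma_s\|_{L^2}\les\ve$ for every $|s|\le1$.

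By \eqref{rank}, $\|\de_h\theta_s\|_{L^\infty_y}\les\big|\int_x^{x+s}|\de_h\ga|\,dx'\big|$. We also have $|\theta_s|\les1$ and $n\les R+|P_{>R}u|^2$ for $R\ge1$. The product rule for $\de_h$ then gives, for $|s|,|h|\le1$,
\begin{equation}\label{phase}
\|\de_h(W^1_s-u^s\ol u)\|_{L^2_{t,x}L^1_y}\les\sup|\theta_s|\,\|\de_h\Gamma_s\|_{L^2}+R|s|\|\de_h\ga\|_{L^2}+\|P_{>R}u\|_{L^6}^2 .
\end{equation}
Taking $R=1$, using \eqref{rank} again, and arguing in the same way for $u^\perp$, we obtain
\begin{equation}\label{W}
\|\de_hW^1_s\|_{L^2_{t,x}L^1_y}+\|\de^y_hW^2_s\|_{L^2_{t,y}L^1_x}\les\ve\qquad(|s|,|h|\le1).
\end{equation}

\section{High-frequency estimates}\label{sec:high}

For $\mu\ge2C_1$ let $Y_\mu=\|P_{>\mu}u\|_{Y(I)}$. We already know that $Y_\mu\les\ve$. Here we prove a much stronger bound.

\begin{prop}\label{prop:high}
Under \eqref{boot}, we have $Y_\mu\les\sup_{|a|\le1}\|\de_au(0)\|_2+\mu^{-100}$ for $\mu\ge2C_1$.
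\end{prop}

\subsection{Setup}
Throughout this section $v=P_{\le1}u$ and $w=P_{>1}u$. The interactions that are not small are collected in the real-linear operator
\[
\cK\zeta=\cC(\zeta,v,v)+\cC(v,\zeta,v).
\]

\begin{lemma}\label{lem:gauge}
There is $\mu_0=\mu_0(M)$ such that, on every interval $J\subset I$,
\[
\|\zeta\|_Y\les\|\zeta-\cI\cK\zeta\|_Y
\]
for all $\zeta\in Y(J)$ with spectrum in $|\xi|\ge\mu_0$.
\end{lemma}

Put $\mu=\mu_0/2$ and $\eta=(\ve+\mu^{-1/2})^{1/2}$. For a kernel $F\in L^2$ with spectrum in $|\xi|\ge\mu$, let
\[
\Lambda F=D^{1/2}(z\ot\ol v),\qquad z=\cI\big((D^{1/2}F)v\big).
\]
The adjoint $\Lambda'$ is given by the same formula with $\cI'$ in place of $\cI$. In both cases, \eqref{slowfast} and Lemma \ref{lem:Y} give $\|z\|_Y\les\|F\|_{L^2}$. Hence $\Lambda$ and $\Lambda'$ are bounded.

Fix an absolute constant $\lambda$ with $|v|^2\le\lambda\varpi$. As in \cite{KL}, we attach opposite real gauges to the two signs of the frequency:
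\[
m=\int_{-\infty}^x\varpi\,dx',\qquad\|F\|_*^2=\sum_\pm\|e^{\mp\lambda m}P_\pm F\|_{L^2}^2 .
\]
Since $0\le m\le\pi M$, this norm is equivalent to the $L^2$ norm. Let $\Pi$ be the projection onto positive time frequencies, where functions are extended by zero outside $J$. We shall prove
\begin{align}
\|\Lambda F\|_*&\le\tfrac12\|F\|_*+C\eta\|F\|_{L^2},\label{contract}\\
\|\Pi\Lambda F\|_{L^2}+\|\Pi\Lambda'F\|_{L^2}&\les\eta\|F\|_{L^2}.\label{nonres}
\end{align}

\begin{proof}[Proof of Lemma \ref{lem:gauge}, assuming \eqref{contract} and \eqref{nonres}]
Let $\zeta_1=\zeta-\cI\cK\zeta$ and $\cT_1=\cT\p_xD^{-1}$. Put
\[
G=D^{1/2}(\zeta\ot\ol v),\qquad G_1=D^{1/2}(\zeta_1\ot\ol v),\qquad F=\cT_1(G+G^\dagger),
\]
where $\dagger$ denotes the adjoint kernel. Then $\cK\zeta=(D^{1/2}F)v$ and $G=G_1+\Lambda F$. Consequently
\[
G=G_1+\Lambda\cT_1G_1^\dagger+\Lambda\cT_1G+\Lambda\cT_1(\Lambda F)^\dagger .
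\]
The operation $\dagger$ reverses time frequencies. So \eqref{nonres} gives
\[
\Big|\iint\bra{\cT_1(\Lambda F)^\dagger,\Lambda'F'}\Big|\les\eta\|F\|_{L^2}\|F'\|_{L^2},
\]
and the last term in the formula for $G$ is $O(\eta\|G\|_{L^2})$. With \eqref{contract} we obtain
\[
\|G\|_*\le C\|\zeta_1\|_Y+(\tfrac14+C\eta)\|G\|_* .
\]
For small $\eta$ this gives $\|F\|_{L^2}\les\|\zeta_1\|_Y$, and hence $\|\cI\cK\zeta\|_Y\les\|\zeta_1\|_Y$.
\end{proof}

The operators $\Lambda$ and $\Lambda'$ commute with $P_\pm$ on the kernels considered. In the next two subsections we may therefore assume that $F=P_\pm F$ and $\|F\|_{L^2}=1$. By density, $F$ may be taken to have bounded spectrum. Let $p$ be a bounded real weight, monotone in $x$, with $|p_{xx}|\les|p_x|\les\varpi$. The equation $Lz=(D^{1/2}F)v$, \eqref{slowfast} and \eqref{garding} give
\begin{equation}\label{weighted}
\begin{aligned}
\Big[\int p|z|^2dx\Big]_{\p J}={}&\iint p_t|z|^2\pm2\iint p_x|D^{1/2}z|^2\\
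&+2\im\iint p\bra{F,D^{1/2}z\ot\ol v}+O(\mu^{-1/2}).
\end{aligned}
\end{equation}

\subsection{Proof of \eqref{contract}}
Take $p=e^{\mp2\lambda m}$ in \eqref{weighted}. The left side is nonnegative. By \eqref{transport}, $|p_t|\les\varpi+\|\sigma_0(t)\|_{L^1_x}$, so the first term on the right is $O(\mu^{-1}+\ve)$. Also $\mp p_x=2\lambda p\varpi\ge2p|v|^2$. Therefore $\alpha=\|p^{1/2}D^{1/2}z\ot\ol v\|_{L^2}$ satisfies
\[
4\alpha^2\le2\alpha\|p^{1/2}F\|_{L^2}+C\eta^2 .
\]
Thus $\alpha\le\frac12\|p^{1/2}F\|_{L^2}+C\eta$, and \eqref{slowfast} gives \eqref{contract}. \qed

\subsection{Proof of \eqref{nonres}}
The time frequencies of $z$ are essentially below $-\mu^2$. We must show that $v$ does not compensate for this. Let $v^\flat=P^y_{\le1}v$, extended constantly in time outside $J$.

\emph{Step 1: the high $y$-frequencies of $v$.} We claim that
\begin{equation}\label{ymass}
B(z,v-v^\flat)\les\eta .
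\end{equation}
Let $\Omega=\int_0^1(2-\tau_h-\tau_{-h})\,dh$, $q=\omega*\bra{\Omega v,v}$ and $p=\int_{-\infty}^xq\,dx'$. Then $|v-v^\flat|^2\les q\les\varpi$. Moreover $p\les\ve^2$, by \eqref{equiv} and \eqref{boot} for $u^\perp$. In view of \eqref{weighted} and \eqref{slowfast}, it suffices to show that
\begin{equation}\label{ygoal}
\iint p_t|z|^2=\iint\Phi\,\p_t\bra{\Omega v,v}=O(\eta^2),\qquad\Phi=\int_x^\infty\omega*|z|^2\,dx' .
\end{equation}
Here $|\Phi|+|\Phi_x|\les1$, $\|\Phi_x\|_{L^3}\les1$ and $\iint|\Phi_x|\varpi\les\mu^{-1}$. With $\ga_1=P_{\le1}\ga$, equation \eqref{trunc} gives
\[
\p_t\bra{\Omega v,v}=-2\p_x\im\bra{\Omega v_x,v}+2\im\bra{e_1,\Omega v}+i\tr\big((\cT\p_x\ga_1)[\Omega,v\ot\ol v]\big).
\]
The first two terms contribute $O(\mu^{-1}+\ve)$, by integration by parts and Lemma \ref{lem:error}. In the third term we write
\[
v\ot\ol v=\ga_1+\ga_2+\ga_3,\qquad\ga_3=-w\ot\ol{P_{>1/3}u}-P_{>1/3}v\ot\ol w .
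\]

For $\ga_1$ we use \eqref{wilson} and its complex conjugate. By Bernstein's inequality in $x$ and \eqref{W}, the main term contributes at most
\[
C\|\p_x\ga_1\|_{L^2}\sup_{0\le s,h\le1}\|P_{\le1}\de^y_hW^2_s\|_{L^2}\les\ve^2 .
\]
Since $|\ga_1|^2\les\varpi+(\omega*|w|^2)^2$ and $\|w\|_{L^6}\les\ve$, the term $\p_xr$ contributes $O(\mu^{-1}+\ve^4)$.

The kernel $\ga_2$ is the sum of $P_{>1}\ga$ and two products with separated spectra. So $\|\ga_2\|_{L^2}\les\ve$, and its contribution is $O(\ve^2)$.

For $\ga_3$, let $v_0=P_{\le1/8}u$ and write $\ga_1=v_0\ot\ol{v_0}+\ga_4$. The spectrum of $v_0$ is separated from those of all the factors in $\ga_3$. Hence $\iint|v_0||\p_xv_0||\ga_3|\les\ve^2$. Each product in $\ga_4$ contains the factor $P_{>1/8}u$. We split its partner by $P_{\le1/32}+P_{>1/32}$, and use \eqref{G1} for the first part and Proposition \ref{prop:long} for the second. This gives $\|D^{1/2}\ga_4\|_{L^2}\les\ve$. Finally, $\|D^{1/2}\ga_3\|_{L^2}+\|\ga_3\|_{L^3}\les\ve^2$ by Lemma \ref{lem:Z}, so \eqref{product} gives $\|D^{1/2}(\Phi\ga_3)\|_{L^2}\les\ve^2$. The pairing of $\cT\p_x\ga_4$ with $\Phi[\Omega,\ga_3]$ is therefore $O(\ve^3)$. This proves \eqref{ygoal} and \eqref{ymass}.

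\emph{Step 2: the time regularity of $v^\flat$.} We claim that
\begin{equation}\label{treg}
\|v^\flat(t+\tau)-v^\flat(t)\|_S\les|\tau|+\ve\bra\tau .
\end{equation}
Let $\square$ range over the unit squares of the $(t,x)$-plane. Each square lies in a tube, so $\|f\|_S^2\le\sum_\square\sup_\square|f|^2$. Suppose this sum is at most one, and put $f'=P_{\le1}f$. Then $f'$ is bounded in $S$, $L^2$, $L^6$ and $L^2_tL^\infty_x$. Splitting $u=Qu+(1-Q)u$, we get $B(f',u)\les1$. Hence, by \eqref{G2},
\[
\Big|\iint\bra{\cN(u),f'}\Big|\les\|P_{\le1}V\|_{L^2}+\|P_{>1}V\|_\cV+\||v|^5\|_{L^2}+\|w\|_{L^6}^5\les\ve .
\]
By duality and the bounded spectrum, $\sum_\square\|1_JP_{\le1}\cN(u)\|^2_{L^1_tL^\infty_x(\square)}\les\ve^2$. On $J$ we have $\p_tv^\flat=i\Delta v^\flat-iP^y_{\le1}P_{\le1}\cN(u)$ and $\|\Delta v^\flat\|_S\les1$. Integrating in time gives \eqref{treg}.

\emph{Step 3: conclusion.} Let $v^\sharp$ be obtained from $v^\flat$ by the smooth cutoff $\varrho(\cdot/\mu)$ in time frequency. By \eqref{treg}, $\|v^\flat-v^\sharp\|_S\les\mu^{-1}+\ve$. With \eqref{slowfast} and \eqref{ymass}, this gives $B(z,v-v^\sharp)\les\eta$.

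Only the part $z^\sharp$ of $z$ with time frequency $\tau\ge-2\mu$ contributes to $\Pi(z\ot\ol{v^\sharp})$. On that part the distance to the Schr\"odinger paraboloid, measured in $\tau$, is at least $\xi^2/2$. By the definition of $Z$, the function $\wt z=1_JU(-t)z$ satisfies $\|\wt z(\cdot+s)-\wt z\|_{L^2}^2\les|s|$. So the part of $z$ at distance $\sim2^k$ from the paraboloid is $O(2^{-k/2})$ in $L^2$. Therefore
\[
\|\Pi D^{1/2}(z\ot\ol{v^\sharp})\|_{L^2}^2\les\|\bra D^{1/2}z^\sharp\|_{L^2}^2\les\sum_{2^k\gtrsim\mu^2}2^{k/2}2^{-k}\les\mu^{-1}.
\]
All three steps apply to both $\cI$ and $\cI'$, so \eqref{nonres} follows. \qed

\subsection{Proof of Proposition \ref{prop:high}}
Now let $\mu\ge\mu_0$ be any large number, and put $w'=P_{>\mu/10}u$. Since $P_{>\mu}\cN(u-w')=0$, we can expand $P_{>\mu}\cN(u)$ into terms that contain $w'$. Their other factors are $v$, $w-w'$ or $w'$. We test these terms against a fast $\zeta$ with $\|\zeta\|_Y\le1$, as in Lemma \ref{lem:Y}. Put $\zeta'=P_{>\mu}\zeta$, and recall that
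\[
\Big|\iint_{J\times\R}\bra{\cC(f_1,f_2,f_3),\zeta'}\Big|\le B_J(f_1,f_2)B_J(\zeta',f_3).
\]

\emph{Case A: $f_1$ or $f_2$ equals $w'$.} Each pair contains a fast function. Unless the other two factors are both $v$, the contribution is $O(\ve Y_{\mu/10})$. The excluded terms form $P_{>\mu}\cK w'$. The difference $P_{>\mu}\cK w'-\cK P_{>\mu}u$ is an average, against the kernel of $P_{\le\mu}$, of similar terms with one $v$ replaced by $\de_av$. Since $\|\de_av\|_S\les|a|$, it contributes $O(\mu^{-1}Y_{\mu/10})$.

\emph{Case B: $f_3=w'$.} Split $f_1$ and $f_2$ by $Q+(1-Q)$. If $Q$ occurs, then the first bilinear factor is $O(\ve)$. Otherwise $f_1$ and $f_2$ have bounded spectrum. We then pair them, or their derivatives, with $w'$ and $\zeta'$ in $L^2$. Each pair gains $\mu^{-1/2}$, so the contribution is $O(\mu^{-1}Y_{\mu/10})$.

\emph{Case C: the quintic terms.} They are bounded by $C(|v|^4+|w|^4+|w'|^4)|w'|$. By \eqref{slowfast}, the part with $v$ contributes $O(\mu^{-1}Y_{\mu/10})$. The rest is $O(\ve^4Y_{\mu/10})$ in $L^{6/5}$.

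Lemmas \ref{lem:Y} and \ref{lem:gauge} now give
\[
Y_\mu\le C\|P_{>\mu}u(0)\|_2+C(\ve+\mu^{-1})Y_{\mu/10}.
\]
For small $\ve$ and large $\mu$, the coefficient of $Y_{\mu/10}$ is at most $10^{-101}$. Iteration proves the proposition. \qed

\section{Energy and Morawetz estimates}\label{sec:energy}

We now improve the first two bounds in \eqref{boot}.

\begin{prop}\label{prop:energy}
Assume \eqref{boot}. Let $N$ be large, and suppose that
\begin{equation}\label{data}
\sup_{|a|\le1}\big(\|\de_au(0)\|_2+\|\de_au^\perp(0)\|_2\big)\le N^{-20}.
\end{equation}
Then both $u$ and $u^\perp$ satisfy
\begin{align}
\sup_{|a|\le1}\|\de_au\|_{L^\infty_IL^2}&\les N^{-1/4},\label{energy}\\
\cG(I)^2&\les N^{-1/20}.\label{morawetz}
\end{align}
\end{prop}

\subsection{Setup}
In this section $h=N^{-1}$, $R=N^{1/10}$, $P=P_{\le R}$ and $v=Pu$. Proposition \ref{prop:high} gives $Y_{R/10}\les N^{-10}$. By \eqref{fastu}, a tensor product containing the factor $P_{>R/10}u$ is $O(N^{-10})$ in $L^2_t\dot H^{1/2}_x$.

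We sum Proposition \ref{prop:high} over the dyadic frequencies up to $R$, and use \eqref{G1} and \eqref{G2} for the bounded frequencies. This gives
\begin{equation}\label{vbounds}
\|f\|_{L^8\cap L^\infty}+\|f\|_{L^\infty_tL^2}\les1,\quad\|\cD(f\ot\ol{u^a})\|_{L^2}\les\bra a\qquad(f=v,\ v_x).
\end{equation}
Splitting at frequency $R^{1/2}$ also gives $\kappa_R\les R^{-1/2}$.

\subsection{Proof of \eqref{energy}}
We show that the truncated energy $h^{-2}(E^1_h+E^2_h)$ is almost conserved.

Let $|s|,|s'|\le h$. Replacing $u$ by $v$ and using \eqref{vbounds}, we find
\[
\|\de_h\Gamma_s\|_{L^2}\les hR^{1/2},\qquad\|\de_h(\Gamma_s^{s'}-\ga)\|_{L^2}\les h^2R^{1/2},\qquad\sup|\theta_s|\les hR .
\]
Combined with \eqref{phase} and \eqref{rank}, these bounds show that, in $L^2_{t,x}L^1_y$,
\[
\de_h\big((W^1_s)^{s'}-\rho\big)=O(h^2R^{3/2}),\qquad\de_h\rho=O(hR^{1/2}),\qquad P_{>R/2}\rho=O(N^{-10}).
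\]
For the last bound, we subtract the density of $P_{\le R/10}u$ and write $P_{>R/2}$ as an average of differences.

Now write $W_s=W^2_s$ and $\nabla_h=h^{-1}\de^y_h$. We apply the three bounds to $u^\perp$ and use Bernstein's inequality in $x$. This gives
\begin{equation}\label{Wy}
\begin{gathered}
\|P\nabla_h(\tau_{s'}W_s-\rho)\|_{L^2}\les hR^2,\\
\|P\nabla_h\rho\|_{L^2}\les R,\qquad\|PP^y_{>R/2}\rho\|_{L^2}\les N^{-9}.
\end{gathered}
\end{equation}
We also have
\begin{equation}\label{Wx}
\|\p_xPW_s\|_{L^2}\les R^{3/2}.
\end{equation}
For $P^y_{>1}W_s$ this follows from \eqref{W} and Bernstein's inequality in $x$. For $P^y_{\le1}W_s$, write $\p_xP$ as an average of differences, and use Bernstein's inequality in $y$ with $\|\de_aW_s\|_{L^1_y}\les|\de_a\ga|$.

By \eqref{axial}, $\frac d{dt}\int_{\R^2}W_h=i\int\tr(V[\tau_h,\ga])\,dx$. Hence \eqref{wilson} gives
\[
\frac d{dt}\,h^{-2}E^2_h=-\re\frac1h\int_0^h\!\!\int_{\R^2}\p_xW_s\cdot\nabla_h\tau_{s-h}W_{h-s}\,dx\,dy\,ds .
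\]
We integrate in time and insert $1=P^2+(1-P^2)$. Since $\int|W_s|^2ds=|\ga|^2$, the part with $1-P^2$ is $O(h^{-2}N^{-20})$.

In the part with $P^2$ we make three replacements. First, we replace $\tau_{s-h}W_{h-s}$ by $\rho$. Second, we exchange $\p_x$ and $\nabla_h$ by summation by parts, and replace $W_s$ by $\rho=W_0$. Third, we replace $\nabla_h$ by $\p_y(P^y_{\le R})^2$. By \eqref{Wy} and \eqref{Wx}, each replacement costs $O(hR^{7/2})$. With $\wt\rho=PP^y_{\le R}\rho$, we obtain
\[
h^{-2}\big(E^2_h(t)-E^2_h(0)\big)=-\int_0^t\!\!\int_{\R^2}\p_x\wt\rho\,\p_y\wt\rho+O(N^{-1/2}).
\]
The rotation by a right angle replaces $E^2_h$ by $E^1_h$ and changes the sign of the integral. So the main terms cancel in the sum.

By \eqref{equiv} and \eqref{data}, we conclude that $h^{-1}\|\de_hu(t)\|_2\les N^{-1/4}$. Hence
\begin{equation}\label{vx}
\|v_x\|_{L^\infty_IL^2}\les N^{-1/4}.
\end{equation}
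Since $\|u-v\|_{L^\infty_IL^2}\les N^{-10}$, this proves \eqref{energy}. \qed

\subsection{Proof of \eqref{morawetz}}
Let $n_v=|v|^2$, $p=\im\bra{v_x,v}$, $\ga_v=v\ot\ol v$ and $\bD v=v_x+\frac i2\p_y^{-1}(v\ol v)\,v$. In \eqref{trunc} we write
\[
H_R=\cT\p_x\ga_v+\tfrac1{16}n_v^2+H',\qquad H'=\cT\p_x(P\ga-\ga_v)+\tfrac1{16}\big((Pn)^2-n_v^2\big).
\]
Both $P\ga-\ga_v$ and $Pn-n_v$ vanish if $u$ is replaced by $P_{\le R/10}u$. So the first part of $H'$ is $O(R^{1/2}N^{-10})$ in $L^2$, and $\|Pn-n_v\|_{L^\infty_tL^1_x}\les N^{-10}$. By \eqref{GN}, the scalar part of $H'$ is $O(N^{-4})$ in $L^2$.

Since $\sgn$ is odd, we have $\tr((\cT\p_x\ga_v)\p_x\ga_v)=0$ and $\bra{\bD v,v}=\frac12\p_xn_v+ip$. A direct computation also gives
\[
2|\bD v|^2=2|v_x|^2+\tr\big((\cT\p_x\ga_v)\ga_v\big)+\tfrac1{24}n_v^3 .
\]
The local laws for mass and momentum therefore read
\begin{align*}
\p_tn_v+2\p_xp&=2\im\bra{e_R,v},\\
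\p_tp+\p_x\big(2|\bD v|^2-\tfrac12\p_x^2n_v\big)&=-\bra{(\p_xH')v,v}+2\re\bra{e_R,v_x}-\p_x\re\bra{e_R,v}.
\end{align*}
For $s\in\R$ let
\[
\mathcal M_s=\int_{x>x'}\big(p(x)n_v^s(x')-n_v(x)p^s(x')\big)\,dx\,dx' .
\]
By \eqref{vx}, $|\mathcal M_s|\les N^{-1/4}$. The local laws give
\[
\big[\mathcal M_s\big]_{\p I}=2\big\|(\bD v)^s\ot\ol v+v^s\ot\ol{\bD v}\big\|_{L^2}^2+\text{errors}.
\]
The errors have the form $\iint\Phi\bra{e_R,f}$ with $f\in\{v,v_x\}$, or $\iint\Phi\bra{(\p_xH')v,v}$. Here $\Phi$ is a translate of $n_v$, or of a primitive of $n_v$ or $p$. By \eqref{vbounds}, $\|\Phi\|_{L^\infty_tW^{1,\infty}_x}+\|\Phi_x\|_{L^4}\les1$. Lemma \ref{lem:error}, \eqref{G2} and H\"older's inequality bound the errors of the first kind by $C\kappa_R$. After an integration by parts, those of the second kind are $O(N^{-4}R^{1/2})$. Hence, uniformly in $s$,
\[
\big\|(\bD v)^s\ot\ol v+v^s\ot\ol{\bD v}\big\|_{L^2}^2\les R^{-1/2}=N^{-1/20}.
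\]
For $s=0$ the trace of this kernel is $\p_xn_v$. So \eqref{rank} and \eqref{GN} give $\|n_v\|_{L^4}^4\les N^{-1/20}$. Since $|\bD v-v_x|\le n_v^{3/2}$, it follows that $\|\p_x(v^s\ot\ol v)\|_{L^2}^2\les N^{-1/20}$ for every $s$. Finally, $\|\cD(\Gamma_s-v^s\ot\ol v)\|_{L^2}\les N^{-10}$. This proves \eqref{morawetz}. \qed

\section{Proof of the main theorem}\label{sec:main}

\emph{A priori bound.} Fix $\ve=\ve(M)$ small, and then $N=N(M,\ve)$ large. Let $\phi$ be a Schwartz solution that satisfies \eqref{data}. Then \eqref{boot} holds on a short interval. Suppose it holds on $[0,T]$. By Propositions \ref{prop:long} and \ref{prop:energy}, its three bounds improve to $\ve/2$, $\ve/2$ and $C\ve$. We use the gluing property of $Z$ and the $L^1_tL^2$ estimate in Lemma \ref{lem:Z}. They show that \eqref{boot} holds on a longer interval, with a step that is uniform for bounded $T$. Hence \eqref{boot} holds for every $T$.

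\medskip
\emph{Difference estimate.} Let $u$ be as above, and let $u+d$ be another Schwartz solution of \eqref{axial} of mass at most $M$. We use $v$, $w$ and $\cK$ from Section \ref{sec:high}. Let $J\subset[0,\infty)$ have left endpoint $t_0$ and length at most one. We have $\|P_{\le1}V\|_{L^1_JL^\infty_x}+\|P_{>1}V\|_\cV\les\ve$. So Lemma \ref{lem:Z} gives $\|u\|_{Z(J)}\les1+\ve\|u\|_{Z(J)}$, and hence $\|v\|_{Z(J)}\les1$. By \eqref{KB}, the norms $Y(J)$ and $Z(J)$ are equivalent.

Write $d=d_1+d_2$ with $d_2=\cI\cK P_{>2\mu_0}d$. Then $Ld_1$ consists of the following terms:
\begin{itemize}
\item $\cK P_{\le2\mu_0}d$ and $\cC(v,v,d)$, which we estimate in $L^1_tL^2$;
\item cubic terms that contain $d$ and a second factor $w$ or $d$;
\item quintic terms bounded by $C(|v|^4+|w|^4+|d|^4)|d|$.
\end{itemize}
As long as $\|d\|_Z\le1$, we therefore have
\[
\|d_1\|_Z\les\|d(t_0)\|_2+(|J|+\ve+\|d\|_Z)\|d\|_Z .
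\]
Moreover, $d_2-\cI\cK d_2=\cI\cK(P_{>2\mu_0}d_1-P_{\le2\mu_0}d_2)$. So Lemma \ref{lem:gauge} gives
\[
\|d_2\|_Z\les\|d_1\|_Z+|J|\|d_2\|_Z .
\]
If $|J|$ and $\|d(t_0)\|_2$ are small in terms of $M$, a continuity argument yields $\|d\|_{Z(J)}\les\|d(t_0)\|_2$. By iteration,
\begin{equation}\label{lip}
\|d\|_{L^\infty([0,T];L^2)}\le Ce^{CT}\|d(0)\|_2 .
\end{equation}
When the right side is not small, \eqref{lip} follows from conservation of mass.

\medskip
\emph{Global well-posedness.} Let $\phi_0\in L^2$ and $M>\|\phi_0\|_2^2$. Translations act continuously on $L^2$, and $\Theta^{-1}$ is continuous. So after one fixed rescaling, \eqref{data} holds for all data in a ball around $\phi_0$. By \eqref{lip}, for every $T$ the solution map is Lipschitz from the Schwartz data in this ball to $C([0,T];L^2)$. It therefore extends to the whole ball. Negative times follow from the reflection symmetry. By continuity, we obtain a mass-preserving flow $\mathcal S_t$ of \eqref{axial} on $L^2$. The flow of \eqref{css} is $\Theta\mathcal S_t\Theta^{-1}$.

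The approximating solutions are Cauchy in $Z$ on compact intervals. By Lemma \ref{lem:Z}(i), the terms $\iint\bra{V,\zeta\ot\ol u}$ and $\iint n^2\bra{u,\zeta}$ converge for every test function $\zeta$. This is the meaning of \eqref{axial} in Remark \ref{rem:sol}.

\medskip
\emph{Scattering.} Write $r^2=x^2+y^2$. For $0\le t<1$ let $t'=t/(1-t)$ and
\[
u^{\rm pc}(t,x,y)=\frac1{1-t}\,e^{-\frac{ir^2}{4(1-t)}}\,u\Big(t',\frac x{1-t},\frac y{1-t}\Big).
\]
This transformation preserves free waves. It also preserves Schwartz solutions of \eqref{axial}, because the phase in $x$ cancels in $\ga$. Hence
\[
U(-t')\mathcal S_{t'}u_0=e^{ir^2/4}\,U(-t)\,\mathcal S_t\big(e^{-ir^2/4}u_0\big)
\]
for Schwartz data, and by continuity for all $u_0\in L^2$. The right side is a locally Lipschitz map from $L^2$ to $C([0,1];L^2)$. So the flow is locally Lipschitz uniformly in $t'\ge0$, and $U(-t')\mathcal S_{t'}u_0$ converges to
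\[
u_+=e^{ir^2/4}U(-1)\mathcal S_1(e^{-ir^2/4}u_0).
\]
The map $u_0\mapsto u_+$ is a homeomorphism of $L^2$, since $\mathcal S_1$ is one.

It remains to return to the Coulomb gauge. With the Fourier transform on $\R^2$, we have in $L^2$
\[
u(t)=(2it)^{-1}e^{ir^2/4t}\,\widehat{u_+}(\cdot/2t)+o(1)\qquad(t\to\infty).
\]
The map $\Theta$ is Lipschitz on bounded sets, and it commutes with $L^2$ dilations and with unimodular factors. Hence $\phi=\Theta(u)$ has the same expansion with $\Theta(\widehat{u_+})$ in place of $\widehat{u_+}$. Thus $\phi$ scatters, with $\widehat{\phi_+}=\Theta(\widehat{u_+})$. The case $t\to-\infty$ is symmetric. Theorem \ref{thm:main} is proved. \qed

\begin{thebibliography}{99}

\bibitem{BBS} L.~Berg\'e, A.~de Bouard and J.-C.~Saut, \emph{Blowing up time-dependent solutions of the planar, Chern--Simons gauged nonlinear Schr\"odinger equation}, Nonlinearity 8 (1995).

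\bibitem{BC} P.~Blue and J.~Colliander, \emph{Global well-posedness in Sobolev space implies global existence for weighted $L^2$ initial data for $L^2$-critical NLS}, Commun. Pure Appl. Anal. 5 (2006).

\bibitem{CK} M.~Christ and A.~Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao, \emph{Almost conservation laws and global rough solutions to a nonlinear Schr\"odinger equation}, Math. Res. Lett. 9 (2002).

\bibitem{Dod} B.~Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$}, Duke Math. J. 165 (2016).

\bibitem{Doi} S.~Doi, \emph{On the Cauchy problem for Schr\"odinger type equations and the regularity of solutions}, J. Math. Kyoto Univ. 34 (1994).

\bibitem{GL} T.~Girardot and J.~Lee, \emph{Derivation of the Chern--Simons--Schr\"odinger equation from the dynamics of an almost-bosonic-anyon gas}, arXiv:2412.13080.

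\bibitem{Gub} M.~Gubinelli, \emph{Controlling rough paths}, J. Funct. Anal. 216 (2004).

\bibitem{Had} S.~Hadama, \emph{Small-data $L^2$ theory for the intermediate NLS and the Calogero--Moser derivative NLS}, arXiv:2608.01138.

\bibitem{Huh} H.~Huh, \emph{Energy solution to the Chern--Simons--Schr\"odinger equations}, Abstr. Appl. Anal. (2013), Art. ID 590653.

\bibitem{JP} R.~Jackiw and S.-Y.~Pi, \emph{Classical and quantal nonrelativistic Chern--Simons theory}, Phys. Rev. D 42 (1990).

\bibitem{KL} N.~Kishimoto and K.~Lee, \emph{Global solution and asymptotic behavior for the kinetic derivative NLS on $\R$}, arXiv preprint, August 2025.

\bibitem{KT} H.~Koch and D.~Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005).

\bibitem{Lim} Z.~M.~Lim, \emph{Large data well-posedness in the energy space of the Chern--Simons--Schr\"odinger system}, J. Differential Equations 264 (2018); arXiv:1512.06605.

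\bibitem{LS} B.~Liu and P.~Smith, \emph{Global wellposedness of the equivariant Chern--Simons--Schr\"odinger equation}, Rev. Mat. Iberoam. 32 (2016), 751--794.

\bibitem{LST} B.~Liu, P.~Smith and D.~Tataru, \emph{Local wellposedness of Chern--Simons--Schr\"odinger}, Int. Math. Res. Not. (2014); arXiv:1212.1476.

\bibitem{OP} S.-J.~Oh and F.~Pusateri, \emph{Decay and scattering for the Chern--Simons--Schr\"odinger equations}, Int. Math. Res. Not. (2015).

\bibitem{OT} T.~Ozawa and Y.~Tsutsumi, \emph{Space-time estimates for null gauge forms and nonlinear Schr\"odinger equations}, Differential Integral Equations 11 (1998).

\bibitem{PV} F.~Planchon and L.~Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem{RY} N.~Rougerie and Q.~Yang, \emph{The 2D Chern--Simons--Schr\"odinger system reduced to 1D}, arXiv:2508.21464.

\bibitem{Tao} T.~Tao, \emph{A pseudoconformal compactification of the nonlinear Schr\"odinger equation and applications}, New York J. Math. 15 (2009).

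\bibitem{Wang} J.~Wang, \emph{A new proof of global well-posedness for the mass-critical nonlinear Schr\"odinger equation and its extension to Hamiltonian systems}, arXiv:2611.41180.

\end{thebibliography}

\end{document}
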